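\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{define}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Sharp list sizes for Reed-Muller codes over general fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

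\begin{abstract}
Bhattacharyya and Bhowmick showed that, over any fixed finite field, a ball whose radius is $\eps$ less than the minimum distance of a Reed-Muller code contains a bounded number of codewords. We find the order of growth of this number in $1/\eps$, for every field size $q$ and every degree $d$.
\begin{enumerate}
\item[(i)] The largest list has size $\Theta_{q,d}(\eps^{-\kappa})$, and the constant in the upper bound is polynomial in $q$. For $d>q/2$ the exponent is $\kappa=\lceil d/(q-1)\rceil$. For $d\le q/2$ it is $1$ or $2$, according to an explicit finite criterion. Over $\F_2$ this replaces the bound $O(\eps^{-8d})$ of \cite{GKZ08} by $\Theta_d(\eps^{-d})$ for $d\ge2$.
\item[(ii)] If the received word is at distance at least $q^{-d-1}$ from the code, its list has size at most $q^{O_d(1)}\eps^{-2}$.
\item[(iii)] For $e\le d$, a ball whose radius is $\eps$ less than the minimum distance for degree $e$ contains at most $(q/\eps)^{O_d(n^{d-e})}$ polynomials of degree $d$ in $n$ variables. This holds in every characteristic.
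\end{enumerate}
\end{abstract}

\section{Introduction}

How many low-degree polynomials can be close to one function? Bounds on this number underlie the construction of hard-core predicates \cite{GL89}, hardness amplification \cite{STV01} and low-error probabilistically checkable proofs \cite{RS97}. The Johnson bound gives an answer from the minimum distance alone, but for multivariate polynomials it stops well before the lists become large.

The general results beyond that point come from higher-order Fourier analysis. Bhowmick and Lovett \cite{BL14} introduced this method to the problem over prime fields, and Bhattacharyya and Bhowmick \cite{BB15} carried it to all finite fields. To work with slack $\eps$, one replaces the received word by a function of about $1/\eps^2$ polynomials, regularizes them, and counts the functions measurable with respect to the resulting factor. The relation between bias and rank on which regularization rests has since been made polynomial \cite{Jan20,Mil19}, and for tensors linear \cite{CY26}. The last step of the argument, however, is at least exponential in $1/\eps$ even if regularization costs nothing.

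In this work, we replace regularization by an induction on the degree that uses random subspaces. This gives bounds with the correct power of $\eps$ over every finite field.

\subsection{Applications}

Throughout, $\K$ is a field with $q=p^r$ elements and $\F$ is its prime subfield.

\subsubsection{List-decoding Reed-Muller codes}

The code $\RM_\K(n,d)$ is the space $\P_d(\K^n)$ of functions $\K^n\to\K$ of degree at most $d$. For $d\ge1$ we always write $d=a(q-1)+b$ with $1\le b\le q-1$, so that $a+1=\lceil d/(q-1)\rceil$. In the normalized Hamming metric $\dist$, the minimum distance of the code is
\[
\de(d)=q^{-a}(1-b/q).
\]
Define
\[
\ell_\K(n,d,\rho)=\max_{g:\K^n\to\K}\bigl|\{f\in\P_d(\K^n):\dist(f,g)\le\rho\}\bigr|,
\qquad
\ell_\K(d,\rho)=\sup_n\ell_\K(n,d,\rho).
\]

We recall what is known about $\ell_\K(d,\de(d)-\eps)$. The case $d=1$ goes back to \cite{GL89,GRS00}. Gopalan, Klivans and Zuckerman \cite{GKZ08} proved the bound $O(\eps^{-8d})$ for $q=2$. They also proved finiteness when $q-1$ divides $d$, and conjectured finiteness in general. Gopalan \cite{Gop10} gave a bound polynomial in $q$ and $1/\eps$ for $d=2$. The conjecture was settled for prime $q$ in \cite{BL14}, and its extension to all $q$ is the main theorem of \cite{BB15}. For growing fields of characteristic $p>d$, Bhowmick and Lovett \cite{BL15} obtained the bound $q^{c(d,s)}$ at $\eps=q^{-s}$, where $c(d,s)$ again comes from regularization. We know of no field other than $\F_2$ for which a bound polynomial in $1/\eps$ was available in all degrees.

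The true exponent turns out to depend on an arithmetic property of $q$ and $d$. Let $\binom{\K}{d}$ be the family of $d$-element subsets of $\K$, and let $E_j(S)$ be the $j$th elementary symmetric function of $S$. Put $\M=\K\otimes_\F\K$, and define $B_N:\K^{2N}\to\M$ by $B_N(u,w)=\sum_{i=1}^N u_i\otimes w_i$.

\begin{define}[Flexibility]\label{def:flex}
The pair $(q,d)$ is \emph{flexible} if there is a nonconstant map $T:\M\to\binom{\K}{d}$ such that $E_j\circ T\circ B_N\in\P_j(\K^{2N})$ for all $N$ and all $1\le j<d$. Set
\[
\kappa(q,d)=\begin{cases}2&\text{if $(q,d)$ is flexible,}\\ \lceil d/(q-1)\rceil&\text{otherwise.}\end{cases}
\]
\end{define}

Our main result is the following.

\begin{thm}[Main list decoding result]\label{thm:main}
For every $d\ge1$ there is $C_d$, and for every $q$ there is $c_{q,d}>0$, such that for all $0<\eps\le\de(d)$,
\[
c_{q,d}\,\eps^{-\kappa(q,d)}\ \le\ \ell_\K(d,\de(d)-\eps)\ \le\ q^{C_d}\,\eps^{-\kappa(q,d)}.
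\]
\end{thm}

The next proposition gives $\kappa$ in closed form for all but finitely many $d$ when $q$ is fixed, and for all but finitely many $q$ when $d$ is fixed. It reduces each remaining pair to a finite search.

\begin{prop}\label{prop:flex}
\begin{enumerate}
\item If $d>q/2$, then $(q,d)$ is not flexible.
\item If two distinct sets in $\binom{\K}{d}$ have the same $E_1,\dots,E_{d-1}$, then $(q,d)$ is flexible. This happens when $q>d^d$, and when $d$ is a proper divisor of $q$ or of $q-1$.
\item In Definition~\ref{def:flex} it suffices to check $N=r(d+1)$.
\end{enumerate}
\end{prop}

For example, the exponents for $d=1,2,3,\dots$ are $2,2,3,4,5,\dots$ over $\F_2$ and $2,1,2,2,3,3,\dots$ over $\F_3$. Exponents above $2$ are caused only by words very near the code.

\begin{thm}[Words far from the code]\label{thm:far}
Let $d\ge1$ and $0<\eps\le\de(d)$. If $g:\K^n\to\K$ has distance at least $q^{-d-1}$ from $\P_d(\K^n)$, then at most $q^{O_d(1)}\eps^{-2}$ codewords are within distance $\de(d)-\eps$ of $g$.
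\end{thm}

\begin{remark}
Theorem~\ref{thm:main} is sharp in $\eps$. The constant $C_d$ given by the proof grows quickly with $d$, and we do not claim that it is close to optimal.
\end{remark}

\subsubsection{Radii beyond the minimum distance}

At larger radii the list grows with $n$. For $e\le d$, the bound $\ell_\K(n,d,\de(e)-\eps)\le\exp(O_{q,d,\eps}(n^{d-e}))$ was proved by Kaufman, Lovett and Porat \cite{KLP12} for $q=2$, with good dependence on $\eps$. It was then proved through regularization for prime $q$ \cite{BL14} and for $p>d$ \cite{BL15}. For small $\eps$ the power of $n$ cannot be lowered \cite{BL14}. We remove the conditions on the field, and obtain an exponent that is logarithmic in $1/\eps$.

\begin{thm}\label{thm:beyond}
For $1\le e\le d$, $n\ge1$ and $0<\eps\le\de(e)$, we have $\ell_\K(n,d,\de(e)-\eps)\le(q/\eps)^{O_d(n^{d-e})}$.
\end{thm}

\subsection{Our Techniques}

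\subsubsection{New Ingredients}

The first ingredient is an \emph{extension lemma} (Lemma~\ref{lem:ext}). It says that when lists are bounded, the whole list on a random subspace of bounded dimension comes from the global list. Its proof compares and glues polynomials on hyperplanes, an idea from low-degree testing \cite{RS97,BKSSZ10,HSS13}.

The second concerns polynomials $F(x,y)$ of degree $d$ whose distance from a function $g(x)$ is hardly more than $\de(d)$. We call them \emph{templates} for $g$. The variant of the Schwartz-Zippel lemma in \cite{BL14} says that the distance is at least $\de(d)$ if $F$ depends on $y$. We analyze near equality, and prove that a template involves only one linear form in $y$ unless $g$ is almost a codeword (Lemma~\ref{lem:rigid}).

The third ingredient separates the exponents $1$ and $2$. From polynomial maps that depend on many linear forms, we extract a restriction which is a nonconstant function of $B_N$ (Lemma~\ref{lem:bilinear}). The proof combines a standard Ramsey argument for matrices (compare \cite{DOOV96}) with three classical devices: the Magnus expansion, the syntactic congruence of automata theory, and differencing of group-valued polynomial maps.

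\subsubsection{Reed-Muller codes}

As in \cite{GL89,GKZ08}, we sort the list by restriction to a random subspace $A$. Two codewords in one class differ by a polynomial of degree at most $d-1$ on each coset of $A$. Over $\F_2$, this is a unique decoding problem, which is how \cite{GKZ08} proceed. Over larger fields it is not, but the radius $\de(d)$ is below $\de(d-1)$ by a margin independent of $\eps$. Induction and the extension lemma therefore apply with $\dim A=O_d(1)$.

We assemble the extensions from the different cosets into a template. For $g$ far from the code, this shows that half of the list has the form $F(x,\lambda(x))$, with $q^{O_d(1)}$ choices of $F$ and with $\lambda$ affine. The parameter $\eps$ enters only when we count the functions $\lambda$. That step is a second moment estimate, close in spirit to the Fourier argument of \cite{Gop10}. For $g$ near the code, we count minimum weight codewords directly.

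\section{Preliminaries}

The degree of a function on $\K^n$ is the total degree of its reduced polynomial, in which all individual degrees are below $q$. We put $\deg0=-\infty$. Affine substitutions do not increase degrees. An \emph{$m$-flat} is an affine subspace of dimension $m$, and $\dist_A$ denotes distance after restriction to a flat $A$. We write $\wt(f)=\dist(f,0)$ and $\de(0)=1$. For $d\ge1$,
\begin{equation}\label{eq:gap}
\de(d)\ge q^{-d},\qquad \de(d-1)-\de(d)=q^{-a-1}\ge q^{-d}.
\end{equation}
Adding dummy variables to a word cannot shrink its list, so $\ell_\K(n,d,\rho)$ is nondecreasing in $n$. By averaging over the new variables, it also leaves the distance to the code unchanged.

\subsection{Polynomials of low weight}

The next statement combines the minimum distance \cite{KLP68}, the description of minimum weight words \cite{DGM70}, and the value of the second weight, due to Erickson, Geil, Rolland and Bruen. All three are stated in \cite[Sections 2--4]{BR14}. In particular, the second weight exceeds $\de(d)$ by at least $q^{-a-2}\ge q^{-d-1}$.

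\begin{thm}\label{thm:low}
Let $d\ge1$ and $0\ne f\in\P_d(\K^n)$. Then $\wt(f)\ge\de(d)$. If $\wt(f)<\de(d)+q^{-d-1}$, then $\wt(f)=\de(d)$ and
\[
f(x)=\one_V(x)\,\pi(\lambda(x)).
\]
Here $V$ is a flat of codimension $a$, $\lambda$ is an affine function that is nonconstant on $V$, and $\pi$ is a univariate polynomial of degree $b$ with $b$ distinct roots in $\K$.
\end{thm}

We call such an $f$ \emph{minimal of degree $d$}. Nonzero constants are minimal of degree $0$. In suitable affine coordinates, a minimal polynomial of degree $d$ is a constant times a product of $d$ distinct factors $x_i-\gamma$. If $q-1$ divides $d$, its support is a flat.

\begin{thm}[Warning \cite{War35}]\label{thm:warning}
Every nonempty fiber of a map $(P_1,\dots,P_k):\K^n\to\K^k$ with $P_i\in\P_{d_i}(\K^n)$ has density at least $q^{-(d_1+\dots+d_k)}$.
\end{thm}

\subsection{Sampling and gluing}

The following three lemmas are standard.

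\begin{lem}\label{lem:sample}
Let $A$ be a uniformly random $m$-flat in $\K^n$.
\begin{enumerate}
\item For $S\subseteq\K^n$, the densities of $S$ in $A$ and in $\K^n$ differ by $\tau$ or more with probability at most $\tau^{-2}q^{-m}$. In particular, at most $q^2\tau^{-2}$ hyperplanes have such a deviation.
\item For $0\ne f\in\P_e(\K^n)$, we have $\Pr[\deg(f|_A)<\deg f]\le q^{e-m}$. This event depends only on the direction of $A$.
\end{enumerate}
\end{lem}
\begin{proof}
Parametrize $A$ by a random injective affine map. Two distinct parameters give a uniform pair of distinct points, whose indicators of $S$ have nonpositive covariance. Chebyshev's inequality gives the first part, since there are at most $q^{n+1}$ hyperplanes.

If the degree of $f$ dropped on $e+1$ hyperplanes with independent linear parts, we could take them to be $x_1=0,\dots,x_{e+1}=0$. Every monomial of top degree would then contain $e+1$ variables, which is impossible. So the degree drops on a random hyperplane of $\K^j$ with probability at most $q^{e-j}$. Sum this over $j>m$ along a random chain of hyperplanes. Finally, a translation changes $f$ only in lower degrees.
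\end{proof}

\begin{lem}\label{lem:var}
Let $\phi:\K^n\times\K\to[-1,1]$ vanish unless $x$ lies in a set of density $\sigma$. For $\gamma>0$, at most $q\sigma/\gamma^2$ affine functions $\lambda:\K^n\to\K$ satisfy $|\E_x\phi(x,\lambda(x))-\E_{x,t}\phi(x,t)|\ge\gamma$.
\end{lem}
\begin{proof}
For $\lambda$ uniform among the $q^{n+1}$ affine functions, the values $\lambda(x)$ are uniform and pairwise independent. Hence $\E_x\phi(x,\lambda(x))$ has mean $\E\phi$ and variance at most $\sigma q^{-n}$.
\end{proof}

\begin{lem}\label{lem:glue}
Suppose that at least $e+1$ hyperplanes with independent linear parts each carry a polynomial of degree at most $e$, and that these polynomials agree on pairwise intersections. Then they have a unique common extension of degree at most $e$.
\end{lem}
\begin{proof}
Take the hyperplanes to be $x_i=0$. A monomial of degree at most $e$ omits one of these variables $x_i$, so its coefficient must be the one it has on $x_i=0$. By pairwise agreement, this does not depend on which omitted variable is used.
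\end{proof}

\section{New Tools}

\subsection{Extension from random flats}

\begin{lem}[Extension lemma]\label{lem:ext}
For every $e\ge1$ there is $C$ with the following property. Let $\rho\ge0$, let $\tau,\beta\in(0,1)$, and suppose that $\ell_\K(e,\rho+2\tau)\le L$. Let $n\ge m\ge C\log_q(qL/(\tau\beta))$ and $g:\K^n\to\K$. Then for at least a $1-\beta$ fraction of $m$-flats $A$, every $P\in\P_e(A)$ with $\dist_A(P,g)\le\rho$ extends to a member of $\P_e(\K^n)$ within distance $\rho+\tau$ of $g$.
\end{lem}
\begin{proof}
Put $\rho_m=\rho$ and $\rho_j=\rho_{j-1}+q^{-j/8}$ for $j>m$. For large $C$, every $\rho_j$ is at most $\rho+\tau$. We extend by one dimension at a time.

Fix $j>m$ and any word $g$ on $\K^j$. Call a hyperplane $H$ \emph{bad} if some $P_H\in\P_e(H)$ with $\dist_H(P_H,g)\le\rho_{j-1}$ has no extension in $\P_e(\K^j)$ within distance $\rho_j$ of $g$. Fix one such $P_H$ for each bad $H$, and let $\beta_j$ be the fraction of bad hyperplanes.

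Let $k=\lfloor j/2\rfloor$. Choose a uniform $k$-flat $J$, and then independent uniform hyperplanes $H_0,\dots,H_{e+1}$ containing $J$. Let $\mathcal E$ be the event that all $H_i$ are bad and all $P_{H_i}|_J$ are equal.

Given $H_0$, the flat $J$ is uniform in $H_0$. By Lemma~\ref{lem:sample}, with probability at least $\beta_j/2$ the hyperplane $H_0$ is bad and $\dist_J(P_{H_0},g)\le\rho+2\tau$. For each $J$, at most $L$ members of $\P_e(J)$ are that close to $g$. Taking the most likely one and using Jensen's inequality, we get
\[
\Pr[\mathcal E]\ge\bigl(\beta_j/(2L)\bigr)^{e+2}.
\]
On the other hand, $\mathcal E$ implies one of the following.
\begin{itemize}
\item The linear parts of the $H_i$ are dependent. Up to scaling, they are uniform nonzero vectors in a space of dimension $j-k\ge k$. So this has probability at most $q^{e+2-k}$.
\item Two distinct bad hyperplanes $H_i,H_{i'}$ carry polynomials that agree on $J$ but not on $H_i\cap H_{i'}$. Given these two hyperplanes, $J$ is uniform in their intersection. By Lemma~\ref{lem:sample}, the total probability is at most $(e+2)^2q^{e-k}$.
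\item All $H_i$ are bad, their linear parts are independent, and the $P_{H_i}$ agree pairwise. By Lemma~\ref{lem:glue} there is a common extension $P$, and it is determined by $H_1,\dots,H_{e+1}$ alone. Since $H_0$ is bad, $\dist(P,g)>\rho_j$, whereas $\dist_{H_0}(P,g)\le\rho_{j-1}$. By Lemma~\ref{lem:sample}, this confines $H_0$ to $q^{2+j/4}$ hyperplanes determined by $P$. At least $q^{k-1}$ hyperplanes contain $J$, so the probability is at most $q^{3+j/4-k}$.
\end{itemize}
Thus $\Pr[\mathcal E]\le q^{O_e(1)-j/4}$, and $\beta_j\le Lq^{O_e(1)-j/(4e+8)}$.

Now choose $\K^n=A_n\supset\dots\supset A_m=A$, each flat a uniform hyperplane of the previous one. Some step is bad with probability at most $Lq^{O_e(1)-m/(4e+8)}\le\beta$. If no step is bad, every $P$ in the statement extends along the whole chain.
\end{proof}

\subsection{Rigidity of templates}

From now on, for a given degree $d\ge1$, we put
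\[
\de=\de(d),\qquad\theta=q^{-d-1},\qquad\eta=q^{-d^2-2d-5}.
\]
Note that $3q^3\eta$ is smaller than each of $\theta$, $q^{-2d}$ and $q^{-d^2}$.

\begin{define}[Template]
A \emph{template} for $g:\K^n\to\K$ with $k$ parameters is a polynomial $F\in\P_d(\K^n\times\K^k)$ with $\Pr_{x,y}[F(x,y)\ne g(x)]\le\de+\eta$. The \emph{instances} of a polynomial $F\in\P_d(\K^n\times\K)$ are the codewords $F(x,\lambda(x))$ with $\lambda$ affine.
\end{define}

The first assertion of the next lemma, and its proof, are from \cite{BL14}.

\begin{lem}\label{lem:line}
Let $F\in\P_d(\K^n\times\K)$ have degree $\Delta\ge1$ in its last variable $t$, with leading coefficient $W(x)$. Then $\Pr[F(x,t)\ne g(x)]\ge\de$ for every $g$. If $F$ is a template for $g$, then $\Delta\in\{b,q-1\}$, the polynomial $W$ is minimal of degree $d-\Delta$, and
\begin{equation}\label{eq:line}
|\{t:F(x,t)\ne g(x)\}|=(q-\Delta)\,\one[W(x)\ne0]
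\end{equation}
for all but a $q\eta$ fraction of $x$.
\end{lem}
\begin{proof}
The left side of \eqref{eq:line} is always at least the right side. As $0\ne W\in\P_{d-\Delta}(\K^n)$,
\[
\Pr[F\ne g]\ge(1-\Delta/q)\,\wt(W)\ge\de(\Delta)\de(d-\Delta).
\]
Direct calculation gives
\[
\de(\Delta)\de(d-\Delta)-\de=
\begin{cases}
q^{-a-2}\Delta(b-\Delta)&\text{if }\Delta\le b,\\
q^{-a-1}(\Delta-b)(q-1-\Delta)&\text{if }b<\Delta\le q-1.
\end{cases}
\]
This is zero for $\Delta\in\{b,q-1\}$ and at least $\theta>\eta$ otherwise. For a template we also get $\wt(W)\le\de(d-\Delta)+q\eta$, so $W$ is minimal by Theorem~\ref{thm:low}. Finally, the difference between the two sides of \eqref{eq:line} is a nonnegative integer of mean at most $q\eta$.
\end{proof}

\begin{lem}[Rigidity]\label{lem:rigid}
If $g$ has distance at least $\theta$ from $\P_d(\K^n)$, then every template $F(x,y)$ for $g$ depends on $y$ through at most one linear form.
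\end{lem}
\begin{proof}
The vectors $v$ such that $F(x,y+tv)=F(x,y)$ for all $x,y,t$ form a subspace. Suppose its codimension is at least $2$. Choose a plane meeting it trivially, and move the remaining coordinates of $y$ into $x$ as dummy variables of $g$. We may thus assume that $y\in\K^2$ and that $F$ has degree $\Delta_v\ge1$ along each of the $q+1$ directions $v$ of the plane. We will find a codeword within distance $2q^3\eta<\theta$ of $g$.

Let $S(x)=\{y:F(x,y)\ne g(x)\}$. Apply Lemma~\ref{lem:line} in each direction $v$. The leading coefficient $W_v$ is then a function of $x$ and of a line $\Lambda$ in that direction. For all but a $(q+1)q^2\eta\le2q^3\eta$ fraction of $x$,
\begin{equation}\label{eq:arc}
|S(x)\cap\Lambda|=(q-\Delta_v)\,\one[W_v(x,\Lambda)\ne0]\qquad\text{for all $v$ and $\Lambda$.}
\end{equation}

We first show that some $\Delta_v$ equals $q-1$. Otherwise all $\Delta_v$ equal $b\le q-2$. Since $\Pr[F\ne g]\ge\de>2q^3\eta$, some $x$ satisfying \eqref{eq:arc} has $S(x)\ne\emptyset$. Counting along the lines through a point of $S(x)$ gives
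\[
|S(x)|=1+(q+1)(q-b-1),
\]
which lies strictly between $q-b$ and $q(q-b)$. But $W_v$ is minimal of degree $a(q-1)$, so its support is a flat. Hence $W_v(x,\cdot)$ is nonzero on $0$, $1$ or $q$ lines, and $|S(x)|\in\{0,q-b,q(q-b)\}$. This is a contradiction.

If $q\ge3$, keep only the coordinate along a direction with $\Delta_v=q-1$, move the other into $x$, and set $j=1$. If $q=2$, keep both coordinates and set $j=2$. In that case any two points form a line, so \eqref{eq:arc} gives $|S(x)|\le1$. In both cases $y\in\K^j$, and for all but a $2q^3\eta$ fraction of $x$, which we call \emph{typical},
\[
F(x,y)=g(x)+w(x)\,\one[y=\zeta(x)]
\]
for some $w(x)\in\K$ and $\zeta(x)\in\K^j$.

Define $W(x)=\sum_yF(x,y)$ and $W_i(x)=\sum_yy_iF(x,y)$ for $i\le j$. Put $d'=d-j(q-1)$. Since $\sum_{t\in\K}t^l=0$ for $0\le l<q-1$, we have $\deg W\le d'$ and $\deg W_i\le d'+1$. Since $q^j\ge3$, we have $\sum_y1=\sum_yy_i=0$. So $W=w$ and $W_i=w\zeta_i$ at typical points.

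Some typical point has $w\ne0$, so $W\ne0$ and $d'\ge0$. Moreover,
\[
\wt(W)\le q^j(\de+\eta)+2q^3\eta<\de(d')+\theta.
\]
Thus $W$ is minimal of degree $d'$. The set where $W=0$ and $W_i\ne0$ contains no typical point, so it has density below $q^{-2d}$. By Theorem~\ref{thm:warning} it is empty.

Choose coordinates in which $W$ is a constant times $d'$ distinct factors $x_l-\gamma$. The reduced polynomial of $W_i$ vanishes on each hyperplane $x_l=\gamma$, so it is divisible by each factor. Hence $W_i=W\lambda_i$ with $\lambda_i$ affine, and $\zeta_i=\lambda_i$ at typical points where $w\ne0$. Now
\[
F(x,0)-W(x)\prod_{i=1}^j\bigl(1-\lambda_i(x)^{q-1}\bigr)
\]
has degree at most $d$ and equals $g(x)$ at every typical point.
\end{proof}

\subsection{Bilinear restrictions}

For $d<q$, let $\Sigma=\{(E_1(S),\dots,E_{d-1}(S)):S\in\binom{\K}{d}\}$. Call a map $c=(c_1,\dots,c_{d-1}):\K^n\to\K^{d-1}$ \emph{split} if it takes its values in $\Sigma$ and $\deg c_j\le j$ for all $j$. Affine substitutions preserve this property. We begin with the basic facts about flexibility.

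\begin{proof}[Proof of Proposition~\ref{prop:flex}]
(1) For $d\ge q$ there is at most one $d$-set. Let $q/2<d<q$, let $T$ satisfy the degree conditions, and put $S(x)=T(B_N(x))$. We have
\[
\prod_{\gamma\in S}(1-\gamma z)\prod_{\gamma\notin S}(1-\gamma z)=1-z^{q-1}.
\]
Comparing coefficients shows inductively that $E_j(\K\setminus S(x))$ has degree at most $j$ for $j\le q-d$, because $q-d\le d-1\le q-2$. So $\prod_{\gamma\notin S(x)}(t-\gamma)$ has degree $q-d$ in $(x,t)$ and weight $d/q=\de(q-d)$. By Theorem~\ref{thm:low} it is a function of one affine form, which must involve $t$. Hence $S(x)=S(0)-\lambda(x)$ for a linear form $\lambda$.

Every element of $\M$ is a sum of $r$ elementary tensors. So for $N>r$, the map $B_N$ is onto even on $\ker\lambda$: if $\lambda$ involves, say, $u_1$, then set $w_1=0$ and use $u_1$ to solve $\lambda=0$. Thus $T$ is constant.

(2) Any map onto the two sets will do. If $q>d^d$, then $\binom qd\ge(q/d)^d>q^{d-1}$, and the pigeonhole principle applies. In the other cases, take two cosets of a subgroup of order $d$ in $\K$ or in $\K^*$. The monic polynomial whose roots are the subgroup is constant on each coset.

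(3) Let $\varphi=E_j\circ T$ with $j<d$. Any $j+2$ elements of $\M$ can be realized by $B_{r(d+1)}$ on disjoint sets of coordinate pairs. So if $\varphi\circ B_{r(d+1)}$ has degree at most $j$, then all $(j+1)$-fold additive differences of $\varphi$ vanish. For any $N$, each monomial of $\varphi\circ B_N$ then involves at most $j$ of the pairs $(u_i,w_i)$. Up to relabeling, it is a monomial of $\varphi\circ B_j$, and so has degree at most $j$.
\end{proof}

\begin{lem}\label{lem:bilinear}
If $d<q$ and $(q,d)$ is not flexible, then every split map is a function of $O_d(1)$ linear forms.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:flex} we have $q\le d^d$, so a bound depending on $q$ and $d$ suffices. Suppose there is none. We will construct a map $T$ as in Definition~\ref{def:flex}.

\emph{Step 1: a homogeneous sequence.} If $c$ has $I$ distinct translates $c(x+\cdot)$, its group of periods has index $I$. The intersection of the $q-1$ dilates of this group is a $\K$-subspace of index at most $I^{q-1}$. Hence split maps have unboundedly many translates.

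Let $X_1$ be a large set of points giving distinct translates of a split map $c$. While $|X_i|\ge2$, choose $y_i$ such that $x\mapsto c(x+y_i)$ is nonconstant on $X_i$. Let $X_{i+1}$ be its largest level set in $X_i$, and pick $x_i\in X_i\setminus X_{i+1}$. As $|X_{i+1}|\ge q^{-d}|X_i|$, we get arbitrarily long sequences with
\begin{equation}\label{eq:order}
c(x_i+y_i)\ne c(y_i+x_j)\qquad\text{for all }i<j.
\end{equation}
Consider the split map $c\bigl(\sum_i(z_{i,1}x_i+z_{i,2}y_i)\bigr)$ in variables $z_i\in\K^2$. Its monomials have the form $z_{i_1}^{\alpha_1}\cdots z_{i_k}^{\alpha_k}$, with $i_1<\dots<i_k$, nonzero $\alpha_l\in\Z_{\ge0}^2$ and $\sum_l|\alpha_l|\le d$. By Ramsey's theorem for hypergraphs, there are arbitrarily long subsequences on which the coefficient depends only on the word $(\alpha_1,\dots,\alpha_k)$. There are finitely many possible tables of coefficients, so we can fix one that occurs for all lengths.

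\emph{Step 2: a finite group.} Let $\mathcal A$ be the free associative $\K$-algebra on symbols $Y_\alpha$ of weight $|\alpha|\ge1$, modulo all words of weight greater than $d$. Put $\phi(z)=1+\sum_\alpha z^\alpha Y_\alpha$ for $z\in\K^2$. The table defines a linear map $\Gamma:\mathcal A\to\K^{d-1}$ such that $\Gamma(\phi(z_1)\cdots\phi(z_M))$ is split for every $M$. By \eqref{eq:order},
\begin{equation}\label{eq:nonhom}
\Gamma(\phi(1,1))\ne\Gamma(\phi(0,1)\phi(1,0)).
\end{equation}
The elements $\phi(z)$ are units, and generate a finite group $G$. The set
\[
G_0=\{\gamma\in G:\Gamma(h\gamma h')=\Gamma(hh')\text{ for all }h,h'\in G\}
\]
is a normal subgroup, and $\Gamma$ is well defined on $G/G_0$. By \eqref{eq:nonhom}, $\phi$ is not a homomorphism from $(\K^2,+)$ to $G/G_0$.

Call a map $\Phi:\K^n\to G$ \emph{admissible} if it is a pointwise product of maps $\phi\circ\Lambda$ with $\Lambda:\K^n\to\K^2$ affine. Since $G$ is finite, admissible maps include the constants and are closed under inverses. They are also closed under products and affine substitutions. An admissible $\Phi$ has degree at most $d$ as an $\mathcal A$-valued function, and $\Gamma\circ\Phi$ is split.

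\emph{Step 3: a bilinear map.} Consider the admissible maps $\Phi:(\K^2)^k\to G$ that equal $1$ whenever one of the $k$ arguments is zero, and that take some value outside $G_0$. The map $\phi$ is an example with $k=1$. Every monomial of $\Phi-1$ involves all $k$ arguments, so $k\le d$. Choose an example with $k$ maximal.

Modulo $G_0$, this $\Phi$ is a homomorphism in each argument. Otherwise, displaying only that argument, $\Phi(z+z')\Phi(z')^{-1}\Phi(z)^{-1}$ would be an example with $k+1$ arguments. The same construction applied to $\phi$ shows that $k\ge2$.

Fix $z_1,\dots,z_k$ with $\Phi(z_1,\dots,z_k)\notin G_0$, and put $\Psi(u,w)=\Phi(uz_1,wz_2,z_3,\dots,z_k)$ for $u,w\in\K$. Expanding $\Psi(u+u',w+w')$ in the two possible orders shows that $\Psi(u,w')$ and $\Psi(u',w)$ commute modulo $G_0$. So $\Psi$ induces a homomorphism $\overline\Psi:\M\to G/G_0$.

Choose $h,h'$ with $\Gamma(h\Psi(1,1)h')\ne\Gamma(hh')$. Then $\mu\mapsto\Gamma(h\overline\Psi(\mu)h')$ is a nonconstant map $\M\to\Sigma$. Its composition with $B_N$ is $\Gamma\bigl(h\prod_i\Psi(u_i,w_i)h'\bigr)$, which is split. Choosing a $d$-set above each point of $\Sigma$ shows that $(q,d)$ is flexible, a contradiction.
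\end{proof}

\section{List decoding of RM codes}

In this section, $g:\K^n\to\K$ is a received word, $0<\eps\le\de$, and
\[
\calL=\{f\in\P_d(\K^n):\dist(f,g)\le\de-\eps\}.
\]
We treat words near the code and far from it separately.

\begin{lem}\label{lem:near}
If $\dist(g,f_0)<\theta$ for some $f_0\in\P_d(\K^n)$, then $|\calL|\le q^{O(d)}\eps^{-\max(2,a+1)}$. Moreover, $f-f_0$ is zero or minimal of degree $d$ for every $f\in\calL$.
\end{lem}
\begin{proof}
The second statement follows from Theorem~\ref{thm:low}. For the first, assume $f_0=0$, and let $S$ be the support of $g$, of density $\sigma$. For nonzero $f=\one_V\,\pi(\lambda)\in\calL$,
\[
\de-\eps\ge\dist(f,g)\ge\de-\Pr[f\ne0,\ g\ne0]+\Pr[f=0,\ g\ne0].
\]
So we may assume $\sigma\ge\eps$, and the support of each such $f$ contains more than half of $S$.

Call an affine function \emph{heavy} if it vanishes on at least a $1/q+1/6$ fraction of $S$. Lemma~\ref{lem:var}, applied to $\one_S(x)\one[t=0]$, shows that there are at most $36q/\sigma$ heavy functions. We claim that $V$ can be taken to be the common zero set of $a$ of them.

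For $q\ge3$, every affine function vanishing on $V$ is heavy. For $q=2$, the support of $f$ is a flat, and the affine functions vanishing on it form a space of dimension $a+1$. Any $a$ independent members define a valid $V$. Take a two-dimensional subspace. Its three nonzero members all vanish on at least half of $S$, and at every other point one of them vanishes. So one of them vanishes on at least $2/3$ of $S$. The heavy members therefore span a subspace of codimension at most $1$, which proves the claim.

Now fix $V$ and $\pi$, and let $F(x,t)=\one_V(x)\pi(t)$. The function
\[
\phi(x,t)=\one[F(x,t)\ne g(x)]-\one[F(x,t)\ne0]
\]
vanishes for $x\notin S$. It has nonnegative mean by Lemma~\ref{lem:line}, since $\wt(F)=\de$. If $F(x,\lambda(x))$ is a minimal polynomial in $\calL$, then $\E_x\phi(x,\lambda(x))\le-\eps$. By Lemma~\ref{lem:var},
\[
|\calL|\le1+(36q/\sigma)^a\cdot q^{d+1}\cdot q\sigma\eps^{-2}.
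\]
Use $\sigma\le1$ if $a=0$, and $\sigma\ge\eps$ if $a\ge1$.
\end{proof}

\begin{lem}[Covering by templates]\label{lem:cover}
Let $d\ge2$, and assume that $\ell_\K(d-1,\de(d-1)-\eta)\le q^{O_d(1)}$. Suppose that $n$ is sufficiently large in terms of $d$, and that $g$ has distance at least $\theta$ from $\P_d(\K^n)$. Then there are $q^{O_d(1)}$ one-parameter templates for $g$ whose instances include at least half of $\calL$.
\end{lem}
\begin{proof}
Put $\tau=\eta/4$ and $L=\ell_\K(d-1,\de+3\tau)$. By \eqref{eq:gap} and the hypothesis, $L\le q^{O_d(1)}$. Let $s$ be the least integer with $q^s>L(2L/\tau)^2$, and put $R=\binom{s+d}{d}+1$. Both are $O_d(1)$. For $f\in\calL$, the set
\[
\calN_f=\{P\in\P_{d-1}(\K^n):\dist(P,g-f)\le\de+2\tau\}
\]
has at most $L$ members. Let $\calN_f^*$ be the set of linear combinations of at most $R$ of them, so that $|\calN_f^*|\le(qL)^R$.

Call an $m$-flat $A'$ \emph{good for $f$} if $\dist_{A'}(f,g)\le\de+\tau$, and every member of $\P_{d-1}(A')$ within distance $\de+\tau$ of $(g-f)|_{A'}$ extends to a member of $\calN_f$. Say that an $m$-dimensional linear subspace $A$ \emph{suits $f$} if
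\begin{itemize}
\item all but a $\tau/4$ fraction of its cosets are good for $f$, and
\item $\deg(Q|_A)=\deg Q$ for every $Q\in\calN_f^*$.
\end{itemize}
By Lemmas~\ref{lem:sample} and~\ref{lem:ext}, we can choose $m=O_d(1)$ so that a random $m$-flat fails to be good for $f$ with probability at most $\tau/16$, and also $(qL)^Rq^{d-m}\le1/4$. We assume $n\ge m+s$. By Markov's inequality and Lemma~\ref{lem:sample}, a random $A$ suits $f$ with probability at least $1/2$.

Fix an $A$ that suits at least half of $\calL$. Sort those codewords by their restriction to $A$. There are at most $q^{\binom{m+d}{d}}$ classes, so it suffices to cover one class. Fix a member $f$ of the class. Let $f'$ be any member, and put $h=f'-f$.

Write $x=(u,y)\in\K^m\times\K^{n-m}$, with $A=\{y=0\}$. As $h(u,0)=0$, every $h(\cdot,y)$ has degree at most $d-1$. If the coset indexed by $y$ is good for both $f$ and $f'$, then $h$ is within $\de+\tau$ of $g-f$ there. So $h$ agrees on that coset with some $P_y\in\calN_f$. Discard each $y$ for which the chosen polynomial $P_y$ is used by less than a $\tau/(2L)$ fraction of all cosets. The remaining set $Y$ has density at least $1-\tau$.

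We next show that $P_y$ depends polynomially on $y$.

\begin{claim}\label{clm:interp}
Let $U\subseteq\calN_f^*$ be a linear space. There is $H\in\P_d(\K^n\times\K^{n-m})$ with $H(\cdot,y)\in U$ for all $y$, such that $H(\cdot,y)=P_y$ whenever $y\in Y$ and $P_y\in U$.
\end{claim}
\begin{proof}
For $i=d-1,\dots,-1$ we construct $H_i$ of degree at most $d$, with $H_i(\cdot,y)\in U$ for all $y$, such that $\deg(P_y-H_i(\cdot,y))\le i$ whenever $y\in Y$ and $P_y\in U$. We start from $H_{d-1}=0$ and finish with $H=H_{-1}$.

Given $H_i$, let $Q_1,\dots,Q_k$ represent a basis of $(U\cap\P_i)/(U\cap\P_{i-1})$, where $\P_{-1}=\{0\}$. The part $\overline Q_l(u)$ of $Q_l(u,y)$ of degree $i$ in $u$ does not depend on $y$. The $\overline Q_l$ are linearly independent, because members of $U$ keep their degree on $A$.

The function $h_i(u,y)=h(u,y)-H_i((u,y),y)$ has degree at most $d$. So its part of degree $i$ in $u$ has coefficients of degree at most $d-i$ in $y$. Apply to this part a system of linear functionals dual to the $\overline Q_l$. This gives polynomials $\gamma_l(y)$ of degree at most $d-i$. Define
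\[
H_{i-1}(x,y)=H_i(x,y)+\sum_l\gamma_l(y)Q_l(x).
\]
Suppose $y\in Y$ and $P_y\in U$, and write $P_y-H_i(\cdot,y)\equiv\sum_l\alpha_lQ_l$ modulo $\P_{i-1}$. Restricting to the coset $y$ shows that $h_i(\cdot,y)$ has degree $i$ part $\sum_l\alpha_l\overline Q_l$. Hence $\alpha_l=\gamma_l(y)$, as required.
\end{proof}

\begin{claim}
The polynomials $P_y$, $y\in Y$, span a space of dimension less than $R$.
\end{claim}
\begin{proof}
There are at most $L$ nonempty sets $\{y\in Y:P_y=P\}$, each of density at least $\tau/(2L)$. By Lemma~\ref{lem:sample} and the choice of $s$, some $s$-flat $Z$ meets all of them. Suppose that $R$ of the $P_y$ are independent, and apply Claim~\ref{clm:interp} to their span. All $R$ of them then occur among the $H(\cdot,y)$ with $y\in Z$. But $H$ has degree at most $d$ in the $s$ coordinates of $Z$, so these span a space of dimension at most $\binom{s+d}{d}=R-1$.
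\end{proof}

We may therefore apply Claim~\ref{clm:interp} to the span $U$ of all the $P_y$. The function $h(u,y)-H((u,y),y)$ has degree at most $d$ and vanishes for $y\in Y$. Its weight is at most $\tau<\de$, so it is zero. Also, $f+H(\cdot,y)$ is within $\de+2\tau$ of $g$ for every $y\in Y$. Thus $f(x)+H(x,y)$ is within $\de+3\tau$ of $g(x)$, and is a template.

By Lemma~\ref{lem:rigid}, $H(x,y)=H'(x,\lambda(y))$ for some nonzero linear form $\lambda$. So $f'$ is an instance of the one-parameter template $f+H'$. Each $H'(\cdot,t)$ lies in $U$, so by interpolation $H'(x,t)=\sum_{i\le d}t^iQ_i(x)$ with $Q_i\in U\subseteq\calN_f^*$. As $f'$ ranges over the class, there are at most $(qL)^{R(d+1)}$ possibilities for $H'$.
\end{proof}

\noindent\textbf{Theorem~\ref{thm:main} (Upper bound, restated).} For $0<\eps\le\de(d)$, we have $\ell_\K(d,\de(d)-\eps)\le q^{O_d(1)}\eps^{-\kappa(q,d)}$.

\begin{proof}[Proof, including Theorem~\ref{thm:far}]
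By adding dummy variables, we may take $n$ large. Every $F\in\P_d(\K^n\times\K)$ has at most $q\eps^{-2}$ instances in $\calL$. This is trivial if $F$ does not depend on $t$. Otherwise $\one[F(x,t)\ne g(x)]$ has mean at least $\de$ by Lemma~\ref{lem:line}, and Lemma~\ref{lem:var} applies.

We prove Theorem~\ref{thm:far} and the bound
\begin{equation}\label{eq:weak}
\ell_\K(d,\de(d)-\eps)\le q^{O_d(1)}\eps^{-\max(2,a+1)}
\end{equation}
together, by induction on $d$. For $d=1$, every codeword is an instance of $F(x,t)=t$. For $d\ge2$, the bound \eqref{eq:weak} in degree $d-1$ gives the hypothesis of Lemma~\ref{lem:cover}. That lemma and the count of instances give Theorem~\ref{thm:far}. With Lemma~\ref{lem:near}, we get \eqref{eq:weak} in degree $d$.

The exponent in \eqref{eq:weak} is $\kappa(q,d)$ unless $d<q$ and $(q,d)$ is not flexible. Assume we are in that case, so that $d\ge2$, $\de=1-d/q$ and $\kappa=1$. Consider polynomials of the form
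\begin{equation}\label{eq:split}
F(x,t)=\gamma\Bigl(t^d+\sum_{j=1}^d(-1)^jc_j(x)t^{d-j}\Bigr),\qquad\gamma\in\K^*,\quad c=(c_1,\dots,c_{d-1})\text{ split}.
\end{equation}
Every one-parameter template that depends on $t$ has this form. Indeed, by Lemma~\ref{lem:line} it has degree $d$ in $t$, and $F(x,\cdot)-g(x)$ has $d$ distinct roots for all but a $q\eta$ fraction of $x$. At those points $c(x)\in\Sigma$. By Theorem~\ref{thm:warning}, each nonempty fiber of $c$ has density at least $q^{-d^2}>q\eta$, so $c(x)\in\Sigma$ everywhere.

In the setting of Lemma~\ref{lem:near}, every member of $\calL$ other than $f_0$ is an instance of one of the polynomials $f_0(x)+\pi(t)$, where $\pi$ has degree $d$ and $d$ distinct roots. These also have the form \eqref{eq:split}. So it suffices to show that each $F$ as in \eqref{eq:split} has at most $q^{O_d(1)}/\eps$ instances in $\calL$.

By Proposition~\ref{prop:flex}(2), there is a unique $d$-set $S(x)$ whose first $d-1$ symmetric functions are $c(x)$. By Lemma~\ref{lem:bilinear}, $S(x)$ depends on $K=O_d(1)$ linear forms. Let $Z(x)=\{t:F(x,t)=g(x)\}$. For each $x$, either $Z(x)=S(x)$ or $|Z(x)|<d$. Let $\sigma$ be the density of the second case. The function
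\[
\phi(x,t)=\one[t\in Z(x)]-\one[t\in S(x)]
\]
vanishes in the first case, and has mean at most $-\sigma/q$.

If the linear part of $\lambda$ is outside the span of the $K$ forms, then $\Pr[\lambda(x)\in S(x)]=d/q$. If also $F(x,\lambda(x))\in\calL$, then $\E_x\phi(x,\lambda(x))\ge\eps$. By Lemma~\ref{lem:var}, the number of instances in $\calL$ is at most
\[
q^{K+1}+\frac{q\sigma}{(\eps+\sigma/q)^2}\le q^{K+1}+\frac{q^2}{\eps}.\qedhere
\]
\end{proof}

\section{Lower bounds}

\noindent\textbf{Theorem~\ref{thm:main} (Lower bound, restated).} For $0<\eps\le\de(d)$, we have $\ell_\K(d,\de(d)-\eps)\ge c_{q,d}\,\eps^{-\kappa(q,d)}$.

\begin{proof}
The left side is at least $1$, so we may assume that $\eps$ is small. Implied constants in this proof depend on $q$ and $d$.

We first obtain the exponent $a+1$ for every pair. The example is the natural one, and we claim no novelty for it (compare \cite{GKZ08}). Choose $n$ with $q^{-n-1}<\eps\le q^{-n}$, and let $g$ be the indicator of the origin. Fix $\pi$ of degree $b$ with $b$ distinct roots and $\pi(0)=1$. For independent linear forms $\lambda_1,\dots,\lambda_{a+1}$, the codeword
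\[
f=\pi(\lambda_{a+1})\prod_{i=1}^a(1-\lambda_i^{q-1})
\]
has distance $\de-q^{-n}$ from $g$. A line through the origin lies in the support of $f$ exactly when all the forms vanish on it. So $f$ determines their span. The number of spans is at least $q^{(a+1)(n-a-1)}=\Omega(\eps^{-a-1})$.

Now let $T$ witness that $(q,d)$ is flexible, so that $d<q$. For $x\in\K^{2N}$, put $S(x)=T(B_N(x))$ and write
\[
\prod_{\gamma\in S(x)}(t-\gamma)=F(x,t)-g(x),\qquad F(x,0)=0.
\]
By flexibility, $F$ has degree $d$. Its instance at $\lambda$ has distance $\de-X(\lambda)$ from $g$, where
\[
X(\lambda)=\Pr_x[\lambda(x)\in S(x)]-d/q.
\]
Each codeword $f$ arises from at most $q^3$ functions $\lambda$. This follows from Lemma~\ref{lem:var}, because $\one[F(x,t)=f(x)]$ has mean at most $d/q\le1-1/q$.

Since $T$ is nonconstant, there is a nontrivial additive character $\psi$ of $\K$ for which the function $\varphi(\mu)=q^{-1}\sum_{t\in T(\mu)}\overline{\psi(t)}$ is nonconstant on $\M$. For a linear form $\lambda$ and uniform $\gamma\in\K$,
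\[
\E_\gamma X(\lambda+\gamma)=0,\qquad
\E_\gamma X(\lambda+\gamma)\overline{\psi(\gamma)}=\E_x\varphi(B_N(x))\psi(\lambda(x)).
\]
Consequently,
\begin{equation}\label{eq:fourier}
\max_\gamma X(\lambda+\gamma)\ge\tfrac12\E_\gamma|X(\lambda+\gamma)|\ge\tfrac12\bigl|\E_x\varphi(B_N(x))\psi(\lambda(x))\bigr|.
\end{equation}
The functions $\psi\circ\lambda$ are all the characters of $\K^{2N}$. It remains to find many large Fourier coefficients of $\varphi\circ B_N$.

A character $\chi$ of $\M$ corresponds to an $\F$-bilinear form on $\K\times\K$. Suppose this form has rank $k\ge1$. In suitable $\F$-linear coordinates, $\chi\circ B_N$ is $\exp\bigl(\frac{2\pi i}{p}\sum_{l\le kN}\xi_l\xi_l'\bigr)$. It therefore has exactly $p^{2kN}$ nonzero Fourier coefficients, all of modulus $p^{-kN}$. In particular, the distribution of $B_N$ tends to the uniform distribution on $\M$.

Let $k$ be the least rank of a nontrivial character occurring in $\varphi$, and let $\varphi_k$ be the sum of the terms of rank $k$. Then $\varphi_k\circ B_N$ has $O(p^{2kN})$ nonzero coefficients, each of size $O(p^{-kN})$. The sum of their squared moduli tends to $\E|\varphi_k|^2>0$. So $\Omega(p^{2kN})$ of them have size $\Omega(p^{-kN})$. The terms of higher rank change each coefficient by $O(p^{-(k+1)N})$, and the constant term changes only one coefficient.

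By \eqref{eq:fourier}, there is $c>0$ such that $\ell_\K(2N,d,\de-cp^{-kN})\ge cp^{2kN}$ for all large $N$. Taking the largest $N$ with $cp^{-kN}\ge\eps$ gives $\Omega(\eps^{-2})$ codewords.
\end{proof}

\section{Radii beyond the minimum distance}

\noindent\textbf{Theorem~\ref{thm:beyond} (Restated).} For $1\le e\le d$, $n\ge1$ and $0<\eps\le\de(e)$, we have $\ell_\K(n,d,\de(e)-\eps)\le(q/\eps)^{O_d(n^{d-e})}$.

\medskip
We first record a recursion on the number of variables, of the kind familiar from recursive decoding of Reed-Muller codes.

\begin{lem}\label{lem:rec}
Let $j\ge2$, $\rho\ge0$ and $\tau_j=2q^{1-j/2}$. Then
\[
\ell_\K(j,d,\rho)\le2\,\ell_\K(j-1,d,\rho+\tau_j)\,\ell_\K(j-1,d-1,\rho+\tau_j)^d.
\]
\end{lem}
\begin{proof}
Let $\dist(f,g)\le\rho$, and choose a random class of $q$ parallel hyperplanes. By Lemma~\ref{lem:sample}, the distance exceeds $\rho+\tau_j$ on one of them with probability at most $q\cdot\tau_j^{-2}q^{1-j}=1/4$. So some class, say the level sets of $x_1$, has no such hyperplane for at least half of the list.

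A codeword is determined by its restrictions to $\min(q,d+1)$ of these hyperplanes. As functions of $x_2,\dots,x_j$, any two restrictions differ by a polynomial of degree at most $d-1$. Count the choices for the first restriction, and then for each of the others.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:beyond}]
We use induction on $d$, and for fixed $d$ on $e$. The case $e=d$ is \eqref{eq:weak}, so let $e<d$. Choose a positive integer $m_0=O(\log_q(q/\eps))$ with $\sum_{j>m_0}\tau_j\le\eps/2$, and put $m=\min(m_0,n)$. Iterating Lemma~\ref{lem:rec} gives
\[
\ell_\K(n,d,\de(e)-\eps)\le\ell_\K(m,d,\de(e))\cdot\Bigl(2\,\ell_\K(n,d-1,\de(e)-\eps/2)^d\Bigr)^n.
\]
By induction on $d$, the second factor is at most $(q/\eps)^{O_d(n^{d-e})}$. The first is at most $q^{O_d(m^{d-e+1})}$. For $e=1$ this follows from the size of the code. For $e\ge2$ it follows by induction on $e$, since $\de(e)\le\de(e-1)-q^{-d}$. Finally, $m^{d-e+1}\le m_0n^{d-e}$ and $q^{m_0}=(q/\eps)^{O(1)}$.
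\end{proof}

\begin{thebibliography}{BKSSZ10}
\small

\bibitem[BB15]{BB15} A.~Bhattacharyya and A.~Bhowmick. Using higher-order Fourier analysis over general fields. arXiv:1505.00619.

\bibitem[BKSSZ10]{BKSSZ10} A.~Bhattacharyya, S.~Kopparty, G.~Schoenebeck, M.~Sudan and D.~Zuckerman. Optimal testing of Reed-Muller codes. \emph{FOCS}, 2010.

\bibitem[BL14]{BL14} A.~Bhowmick and S.~Lovett. List decoding Reed-Muller codes over small fields. arXiv:1407.3433.

\bibitem[BL15]{BL15} A.~Bhowmick and S.~Lovett. Bias vs structure of polynomials in large fields, and applications in information theory. arXiv:1506.02047.

\bibitem[BR14]{BR14} S.~Ballet and R.~Rolland. On low weight codewords of generalized affine and projective Reed-Muller codes. \emph{Des. Codes Cryptogr.}, 2014. Section numbers refer to arXiv:1203.4592.

\bibitem[CY26]{CY26} Q.~Chen and K.~Ye. Partition rank and analytic rank over finite field. arXiv:2611.30721.

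\bibitem[DGM70]{DGM70} P.~Delsarte, J.-M.~Goethals and F.~J.~MacWilliams. On generalized Reed-Muller codes and their relatives. \emph{Information and Control}, 16, 1970.

\bibitem[DOOV96]{DOOV96} G.~Ding, B.~Oporowski, J.~Oxley and D.~Vertigan. Unavoidable minors of large 3-connected binary matroids. \emph{J. Combin. Theory Ser. B}, 66, 1996.

\bibitem[GKZ08]{GKZ08} P.~Gopalan, A.~Klivans and D.~Zuckerman. List-decoding Reed-Muller codes over small fields. \emph{STOC}, 2008.

\bibitem[GL89]{GL89} O.~Goldreich and L.~Levin. A hard-core predicate for all one-way functions. \emph{STOC}, 1989.

\bibitem[Gop10]{Gop10} P.~Gopalan. A Fourier-analytic approach to Reed-Muller decoding. \emph{FOCS}, 2010.

\bibitem[GRS00]{GRS00} O.~Goldreich, R.~Rubinfeld and M.~Sudan. Learning polynomials with queries: the highly noisy case. \emph{SIAM J. Discrete Math.}, 13, 2000.

\bibitem[HSS13]{HSS13} E.~Haramaty, A.~Shpilka and M.~Sudan. Optimal testing of multivariate polynomials over small prime fields. \emph{SIAM J. Comput.}, 42, 2013.

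\bibitem[Jan20]{Jan20} O.~Janzer. Polynomial bound for the partition rank vs the analytic rank of tensors. \emph{Discrete Analysis}, 2020.

\bibitem[KLP68]{KLP68} T.~Kasami, S.~Lin and W.~Peterson. New generalizations of the Reed-Muller codes I: primitive codes. \emph{IEEE Trans. Inform. Theory}, 14, 1968.

\bibitem[KLP12]{KLP12} T.~Kaufman, S.~Lovett and E.~Porat. Weight distribution and list-decoding size of Reed-Muller codes. \emph{IEEE Trans. Inform. Theory}, 58, 2012.

\bibitem[Mil19]{Mil19} L.~Mili\'cevi\'c. Polynomial bound for partition rank in terms of analytic rank. \emph{Geom. Funct. Anal.}, 29, 2019.

\bibitem[RS97]{RS97} R.~Raz and S.~Safra. A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP. \emph{STOC}, 1997.

\bibitem[STV01]{STV01} M.~Sudan, L.~Trevisan and S.~Vadhan. Pseudorandom generators without the XOR lemma. \emph{J. Comput. System Sci.}, 62, 2001.

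\bibitem[War35]{War35} E.~Warning. Bemerkung zur vorstehenden Arbeit von Herrn Chevalley. \emph{Abh. Math. Sem. Univ. Hamburg}, 11, 1935.

\end{thebibliography}

\end{document}
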